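# Exponential mixing for the stochastic complex Ginzburg–Landau equation with one Brownian motion, or with a parameter-free number of modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Odasso proved exponential mixing for the white-forced complex Ginzburg–Landau equation on a bounded domain when the noise is non-degenerate on $N_0$ modes. His $N_0$ depends on the viscosities, the nonlinearity and the strength of the noise. We show that $N_0$ can be chosen to depend on the domain alone, for the same type of Lipschitz multiplicative noise. Two modes suffice on an interval, and $d+1$ on a ball. We also show that, in every dimension, a single real Brownian motion acting through an explicit profile supported in an arbitrarily small ball gives exponential mixing. Both results allow non-integer powers and are uniform over all initial data.

## 1. Introduction

Let $D\subset\mathbb R^d$ be bounded, connected and smooth. Regard $H=L^2(D;\mathbb C)$ as a real Hilbert space, with $\langle u,v\rangle=\operatorname{Re}\int u\bar v$ and norm $\|\cdot\|$. Write $\|\cdot\|_p$ for the $L^p$ norm. Let $A=-\Delta$ with Dirichlet conditions, let $(e_j,\mu_j)$ be its real eigenbasis with $e_1>0$, and put $H_s=D(A^{s/2})$.

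For $\varepsilon,\eta,\sigma>0$ set
$$a=\varepsilon+i,\quad c=\eta+i\lambda,\quad F(u)=|u|^{2\sigma}u,\quad \mathcal N(u)=a\Delta u-cF(u),\quad L(u)=a\Delta-cF'(u).$$
Derivatives of $F$ are real derivatives on $\mathbb C=\mathbb R^2$. We study
$$du=\mathcal N(u)\,dt+b(u)\,dW,\qquad u(0)=u_0\in\mathcal X,\tag{1}$$
where $W$ is a cylindrical Wiener process on $H$, in two cases.

- **Case 1:** $\lambda=\pm1$, $\sigma<2/d$, $\mathcal X=H$.
- **Case 2:** $\lambda=1$, $(d-2)\sigma<2$, $\mathcal X=H_1$.

We consider two kinds of noise. Fix an integer $k\ge2$ with $k>d/2$.

**(M) Modal noise.** Let $P$ be the projection onto $E=\operatorname{span}_{\mathbb C}(e_1,\dots,e_N)$, and let $Q=1-P$. The map $b:H\to\mathcal L_2(H,H_k)$ is bounded and Lipschitz, $b(u)=b(Pu)$, and $PbQ=QbP=0$. The operator $Pb(u)P$ is invertible on $E$, with uniformly bounded inverse.

**(S) A single Brownian motion.** Here $b(u)dW=g\,d\beta$, where $\beta$ is a real Brownian motion and $0\le g\in C_c^\infty(D)$, $g\not\equiv0$.

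Well-posedness of (1) in these subcritical ranges is standard; see [1]. We write $\mathcal P_t$ for the Markov semigroup.

### Previous results

Odasso [1, Theorem 2.1] treats (M) with $k=2$, assuming also $\sigma<3/2$ in Case 1. He proves exponential mixing for Lipschitz observables on $H^s$, $s<2$, provided
$$N\ge N_0\big(\sup\|b\|_{\mathcal L_2(H,H_2)},\varepsilon,\eta,\sigma,D\big).$$
The threshold comes from a Foias–Prodi estimate, and it grows without bound as $\varepsilon\to0$ or as the noise becomes strong. Similar conditions appear in Hairer [2], in Odasso's extension to more general coefficients [3], and in the whole-space result of Nersesyan and Zhao [4].

The closest results for more degenerate noise are the following.

- Hairer and Mattingly [5] need no such threshold for *additive* noise and *polynomial* nonlinearities, under a bracket condition. See also [6] for the real Ginzburg–Landau equation. Liu and Lu [7] treat the cubic wave equation on $\mathbb T^3$ with four additive profiles.
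- Kuksin, Nersesyan and Shirikyan [8] and Nersesyan [9] treat the complex equation on a torus with few modes, localized in space in [9]. Their noise is *bounded*, not white.
- For spatially localized *white* noise, Liu, Xiang and Zhang treat the one-dimensional Allen–Cahn equation [10] and a Navier–Stokes–heat system [11]. Both results require sufficiently many modes, depending on the strength of the noise.

### New results

Say that (1) is **uniformly exponentially mixing** if it has a unique invariant probability measure $\nu$ on $\mathcal X$ and the following holds for every $s\in[0,3)$. The norm $\|u\|_{H^s}$ has all moments under $\nu$, and there are $C,\alpha>0$ such that
$$\sup_{u_0\in\mathcal X}\Big|\mathbb Ef(u(t))-\int f\,d\nu\Big|\le Ce^{-\alpha t}\|f\|_{\mathrm{Lip}_b(H^s)},\qquad t\ge1.\tag{2}$$

Let $N_*(D)$ be the least $N$ for which there is a nonempty open set $G\subset D$ such that
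$$x\in G,\quad y\in D,\quad e_j(x)=e_j(y)\ \text{ for all } j\le N\quad\Longrightarrow\quad x=y.\tag{3}$$

**Theorem 1.** *In Cases 1 and 2, equation (1) with noise (M) is uniformly exponentially mixing whenever $N\ge N_*(D)$.*

For $g$ as in (S), put $G=\{g>0\}$. Call a smooth function $v$ *tame* if $|\partial^\alpha v|\le C_{\alpha,\kappa}\,g^{1-\kappa}$ for all multi-indices $\alpha$ and all $\kappa\in(0,1)$. Let $\mathcal A_g$ be the smallest subalgebra of $C^\infty(G;\mathbb R)$ that is stable under $\Delta$ and contains $\chi(g)$ for every $\chi\in C^\infty(0,\infty)$. Call $g$ *admissible* if it is tame and $\mathcal A_g$ separates the points of $G$. This condition involves no parameter of the equation, and it is preserved when $g$ is multiplied by a positive constant.

**Theorem 2.** *In Cases 1 and 2, equation (1) with noise (S) is uniformly exponentially mixing whenever $g$ is admissible.*

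**Proposition 3.** *The number $N_*(D)$ is finite. It is at most $2$ for an interval and at most $d+1$ for a ball. Every ball in $D$ contains the support of an admissible $g$.*

For $d\le3$, (M) with $k=2$ is the noise hypothesis H1–H3 of [1], with $H^2$ read as $D(A)$. On smooth domains, Theorem 1 therefore removes all dependence of Odasso's threshold on the equation and on the noise, and it strengthens his conclusion. Theorem 2 attains the smallest possible nonzero rank. To my knowledge, both theorems are new even for the cubic equation.

There are three limitations. For $d\ge4$ we require more spatial smoothness of $b$ than [1] does. We do not treat domains with corners. The constants in (2) depend on the parameters and are not explicit.

### Method

For non-integer $\sigma$, the function $F$ is not smooth at $0$, so repeated Lie brackets are not available along a general trajectory. We show that, with probability bounded below, the solution takes all its values in the upper half-plane, where $F$ is analytic. On that event the linearized equation is approximately controllable. We then show that controllability *with positive probability* is enough for mixing. The coupling pastes together finitely many adapted Girsanov shifts, which is why Lipschitz coefficients suffice.

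Several ideas come from earlier work.

- Brackets along the adjoint equation, and the use of Stone–Weierstrass, follow [5].
- Deducing contraction from dense range and compactness follows [8] and, for white noise, [7, 12]. The criterion of [7] assumes almost surely dense range.
- The weighted distance is of the type used in [7, 13].
- Rescaling large shifts is a device of geometric control [14].
- The combination of saturation with a localized force appears in [9].
- Lemma 10 is a version of "true roughness" [15].

## 2. Proof of Proposition 3

Take a ball $B\Subset D$ and real functions $\psi_0\in C_c^\infty(B)$ and $\psi_1,\dots,\psi_d\in C_c^\infty(D)$, with $\max\psi_0=1$ and $\psi_j=x_j$ on $B$. Their eigenfunction expansions converge in $C^1(\bar D)$. For large $N$, the set $G=\{P\psi_0>1/2\}$ is therefore a nonempty subset of $B$, and $(P\psi_1,\dots,P\psi_d)$ is injective on $B$. This gives (3).

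On $(0,1)$, the ratio $e_2/e_1=2\cos\pi x$ is injective. On a ball centred at $0$, $e_1$ is strictly decreasing in $|x|$. The second eigenspace is spanned by the functions $J(|x|)x_j/|x|$, where $J>0$ between the centre and the boundary. So the first $d+1$ eigenfunctions separate points.

For the last claim, place the origin at the centre of the given ball and put
$$q(x)=|x|^2+x_1^{2d+3}+\sum_{j=2}^dx_1^jx_j .$$
Choose $r$ so small that $\{|x|\le2r\}$ lies in the ball and $q\ge|x|^2/2$ there. Define
$$g=\exp\Big(-\frac1{r^2-q}\Big)\ \text{ on } G=\{|x|<2r,\ q<r^2\},\qquad g=0\ \text{ elsewhere}.$$
Each derivative of $g$ is bounded by $Cg(1+|\log g|)^n$ for some $n$, so $g$ is tame.

The algebra $\mathcal A_g$ contains $q$, and hence $\Delta^{d+1}q=(2d+3)!\,x_1$. It is then stable under $\partial_1$, because $2\partial_1f=\Delta(x_1f)-x_1\Delta f$. For $2\le j\le d$, the function $\partial_1^jq-j!\,x_j$ is a polynomial in $x_1,x_{j+1},\dots,x_d$. By downward induction, $\mathcal A_g$ contains every coordinate. ∎

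## 3. Estimates and accessibility

In (S), put $E=\mathbb Rg$, let $P$ be the projection onto $E$, and take $b=\|g\|P$. In both settings, $b(u)=b(X)$ with $X=Pu$, and $b(X)E=E$. We use the completed filtration of $W$.

A *control* is a progressively measurable $E$-valued process $h$ with $\int_0^T\|h\|^2dt<\infty$ almost surely. It is *bounded* if this integral is at most a deterministic constant $\delta^2$. In that case put $W^h=W+\int_0^\cdot h\,dt$. Girsanov's theorem and Pinsker's inequality give
$$\|\operatorname{Law}(W^h)-\operatorname{Law}(W)\|_{TV}\le\delta.\tag{4}$$
By pathwise uniqueness, the solution driven by $W^h$ is the measurable solution map of (1) evaluated at $W^h$.

In Case 1, let $\mathcal H(u)=\|u\|^2$ and $p=2\sigma+2$. In Case 2, let
$$\mathcal H(u)=\tfrac12\|\nabla u\|^2+\tfrac1{2\sigma+2}\|u\|_{2\sigma+2}^{2\sigma+2},\qquad p=4\sigma+2.$$
Put $\mathcal D(u)=\|u\|_p^p$. As in [1, §§2.4–2.5], Itô's formula gives constants $\kappa_0,\gamma>0$ and a continuous local martingale $M$ such that
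$$d\mathcal H+\kappa_0(\mathcal H+\mathcal D)\,dt\le C\,dt+dM-\gamma\,d[M].\tag{5}$$
In Case 1 this follows from $d[M]\le C\|u\|^2dt$. In Case 2 the dissipation is
$$\varepsilon\|Au\|^2+\eta\mathcal D+(\varepsilon+\eta)\langle Au,F(u)\rangle,$$
whose last term is nonnegative. It absorbs the Itô correction, which is at most $C(1+\|u\|_{2\sigma+2}^{2\sigma})$, and a small multiple of $d[M]/dt\le C\|Au+F(u)\|^2$.

**Lemma 4.** *Let $u$ and $u'$ be solutions driven by $W$ and $W^h$, and put $r=u'-u$. Suppose $\|r(0)\|^2+\int_0^T\|h\|^2dt\le\delta^2$. Then $\sup_{t\le T}\|r(t)\|/\delta$ is bounded in probability, uniformly when $\mathcal H(u_0)$ is bounded. For all sufficiently small $\theta_0\in(0,1]$, depending on $T$,*
$$\mathbb E\Big[(\|r(T)\|/\delta)^{\theta_0}e^{\gamma\mathcal H(u(T))}\Big]\le C_T\exp\big(\gamma e^{-\kappa_0T}\mathcal H(u_0)\big).\tag{6}$$

*Proof.* As in [1], we use the pointwise bound
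$$\operatorname{Re}\big[c(F(u+r)-F(u))\bar r\big]\ge-C|u|^{2\sigma}|r|^2 .$$
To see it, fix a large $K$. If $|r|\ge K|u|$, the left side is at least $\eta|r|^{2\sigma+2}-C|u||r|^{2\sigma+1}\ge0$. Otherwise, use the mean value theorem.

The Hölder and Gagliardo–Nirenberg inequalities give
$$\int|u|^{2\sigma}|r|^2\le C\|u\|_p^{2\sigma}\|\nabla r\|^{2d\sigma/p}\|r\|^{2-2d\sigma/p}.$$
In both cases $(d+2)\sigma<p$. Young's inequality and Itô's formula therefore give
$$d\|r\|^2\le\big(C_1(1+\mathcal D(u))\|r\|^2+\|h\|^2\big)dt+d(\text{local martingale}).$$
Put $\Gamma_t=C_1\int_0^t(1+\mathcal D(u))$. Then $\mathbb E[e^{-\Gamma_\tau}\|r(\tau)\|^2]\le\delta^2$ for every stopping time $\tau\le T$. Since (5) bounds $\mathbb E\Gamma_T$, the first claim follows.

Multiply (5) by $e^{\kappa_0(t-T)}\le1$ and use the exponential supermartingale. This gives
$$\mathbb E\exp\Big(2\gamma\mathcal H(u(T))+2\gamma\kappa_0e^{-\kappa_0T}\int_0^T\mathcal D\Big)\le C\exp\big(2\gamma e^{-\kappa_0T}\mathcal H(u_0)\big).$$
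If $\theta_0C_1\le2\gamma\kappa_0e^{-\kappa_0T}$, the Cauchy–Schwarz inequality yields (6). ∎

Let $C_0^1$ be the space of $C^1(\bar D)$ functions that vanish on $\partial D$. We use the standard $L^p$–$L^q$ and analytic smoothing estimates for $e^{-aAt}$. In particular, its norm from $L^\infty$ to $C_0^1$ is at most $Ct^{-3/4}$.

**Lemma 5.** *Let $0<t_0<T$ and $s<3$. The norm of $u$ in $C([t_0,T];C^{5/4}(\bar D)\cap H_s)$ has all moments, bounded uniformly in $u_0\in\mathcal X$. If $u_0$ ranges over a bounded subset of $C_0^1$, then $\sup_{t\le T}\|u(t)\|_{C^{1/2}}$ is bounded in probability. The same holds when $b=0$.*

*Proof.* By Itô's formula and Jensen's inequality, $y=\mathbb E\|u\|^{2n}$ satisfies $y'\le C-C^{-1}y^{1+\sigma/n}$. So $y(t_0/4)$ is bounded independently of $u_0$. The energy identity then bounds all moments of
$$\sup_{[t_0/4,T]}\|u\|^2+\int_{t_0/4}^T\big(\|\nabla u\|^2+\|u\|_{2\sigma+2}^{2\sigma+2}\big)dt.$$

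Let $\mathcal G=\|\nabla u\|^2$ in Case 1 and $\mathcal G=\mathcal H$ in Case 2. For some $K,\gamma_1>0$ and a local martingale $M'$,
$$d\mathcal G\le C(1+\|u\|^K)\,dt+dM'-\gamma_1d[M'].$$
In Case 2 this is (5). In Case 1 it follows from $\|F(u)\|\le C\|Au\|^{\sigma d/2}\|u\|^{2\sigma+1-\sigma d/2}$ and $\sigma d<2$, as in [1, §2.7]. Integrate from a time $t_1\in[t_0/4,t_0/2]$. The supremum of the contribution of the last two terms has an exponential tail, uniformly in $t_1$. Averaging over $t_1$ bounds all moments of $\sup_{[t_0/2,T]}\|\nabla u\|$.

Let $Z(t)=\int_0^te^{-aA(t-t')}b(u)\,dW$. By the factorization method [16], $Z$ has uniformly bounded moments in $C([0,T];H_{s'})$ for every $s'<k+1$. For $s'$ close to $k+1$, we have $H_{s'}\subset C^{5/4}\cap H_s$.

Choose $q_0>\max(\sigma d,2\sigma+1)$ with $H_1\subset L^{q_0}$. Suppose $u$ is bounded in $L^q$ with $q\ge q_0$. Duhamel's formula for $u-Z$ then bounds $u$ in $L^{q'}$, on a slightly shorter time interval, whenever $1/q'>(2\sigma+1)/q-2/d$. Since $2/d-2\sigma/q_0>0$, finitely many steps reach $L^\infty$. One more step reaches $C^{5/4}$. Then $F(u)$ is bounded in $H_1$, and a last step reaches $H_s$. All these bounds are polynomial, so moments are preserved.

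For data bounded in $C_0^1$, run the same argument from time $0$, using that $e^{-aAt}$ is bounded on $W_0^{1,q}$ for $1<q<\infty$. ∎

By Lemmas 4 and 5 and interpolation, for $t>0$ the solution $u(t)\in C_0^1$ depends continuously in probability on $u_0\in\mathcal X$. In particular $\mathcal P_t$ is Feller. The Krylov–Bogolyubov argument gives an invariant measure $\nu$, and Lemma 5 gives its moments.

**Decoupling for noise (M).** Put $b_0=PbP$, $b_1=QbQ$, $W_0=PW$, $W_1=QW$ and
$$\vartheta=b_0(X)^{-1}P\mathcal N(u),\qquad\text{so that}\qquad dX=b_0(X)(dW_0+\vartheta\,dt).$$
For $u_0\in C_0^1$, let $\tau_R=\inf\{t:\|u(t)\|_\infty\ge R\}$. On a fixed time interval, Girsanov's theorem gives an equivalent probability $\mathbb P_R$ under which $\tilde W_0=W_0+\int_0^{\cdot\wedge\tau_R}\vartheta\,dt$ and $W_1$ are independent Wiener processes. Up to $\tau_R$, the process $X$ equals the strong solution $\tilde X$ of $d\tilde X=b_0(\tilde X)d\tilde W_0$. Under $\mathbb P_R$, this $\tilde X$ is independent of $W_1$.

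By Hopf's lemma, $e_1$ is comparable to the distance to $\partial D$. Hence $v\mapsto v/e_1$ is bounded from $C_0^1$ to $L^\infty$, and
$$\mathcal O=\Big\{v\in C_0^1:\ \inf_D\frac{\operatorname{Im}v}{e_1}>0\Big\}$$
is an open convex cone.

**Lemma 6.** *There is $u_*\in\mathcal O$ with the following property. If $\mathcal U$ is a $C_0^1$-neighbourhood of $u_*$ or of $0$, there are $T,p_0>0$ such that $\mathbb P(u(t)\in\mathcal U)\ge p_0$ for all $u_0\in\mathcal X$ and $t\ge T$.*

*Proof.* **The target.** Take $g_0=e_1$ in (M) and $g_0=g$ in (S). Let $\dot v+aAv=1_{[0,1]}g_0$ with $v(0)=0$. Since $\mu_1$ is simple,
$$e^{a\mu_1t}v(t)\to z_0e_1\ \text{ in } C^1,\qquad z_0=\langle g_0,e_1\rangle\frac{e^{a\mu_1}-1}{a\mu_1}\ne0.$$
Choose a large $T_2$ with $e^{-i\mu_1T_2}z_0=i|z_0|$. Then $v(T_2)\in\mathcal O$. The solution of
$$\dot w=\mathcal N(w)+\kappa1_{[0,1]}g_0,\qquad w(0)=0,$$
equals $\kappa v+O(\kappa^{1+2\sigma})$ in $C^1$. For small $\kappa>0$ we may therefore take $u_*=w(T_2)$. The target $0$ corresponds to $\kappa=0$.

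**A deterministic path.** We may assume $\mathcal U$ is open. By Lemma 5 with $b=0$ and exponential decay in $H$, unforced solutions tend to $0$ in $C^1$, uniformly in their initial data. Wait for a long time $T_1$ and then apply the force above. With $T'=T_1+T_2$, every $u_0\in C_0^1$ is the starting point of a bounded solution of $\dot w=\mathcal N(w)+h$, with $h\in L^\infty(0,T';E)$ and $w(T')\in\mathcal U$.

**Positive probability.** Take $R>1+\sup_t\|w\|_\infty$. Up to $\tau_R\wedge T'$, Duhamel's formula and the singular Gronwall lemma bound $\|u-w\|_{C^1}$ by a constant times
$$\sup_t\Big\|g\beta(t)-\int_0^th\Big\|\quad\text{in (S)},\qquad \sup_t\big(\|\tilde X-Pw\|+\|\tilde Z\|_{C^1}\big)\quad\text{in (M)}.$$
Here $\tilde Z(t)=\int_0^te^{-aA(t-t')}b_1(\tilde X)\,dW_1$.

Each quantity is arbitrarily small with positive probability. In (S) this is clear. In (M), work under $\mathbb P_R$. The uniformly elliptic diffusion $\tilde X$ has full support among continuous paths starting at $Pu_0$ [17, §I.8]. Given $\tilde X$, the process $\tilde Z$ is a centred Gaussian element of $C([0,T'];C_0^1)$, so it charges every ball around $0$.

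When the quantity is small enough, $\tau_R>T'$ and $u(T')\in\mathcal U$. Thus $u_0\mapsto\mathbb P(u(T')\in\mathcal U)$ is positive on $C_0^1$. It is lower semicontinuous, so it is bounded below on compact sets. By Lemma 5, there is a compact set that contains $u(1)$ with probability at least $1/2$, for every $u_0\in\mathcal X$. The Markov property gives the claim with $T=T'+1$. ∎

## 4. From linearized controllability to mixing

Fix $T>0$ and a solution $u$ starting at $v\in C_0^1$. By Rademacher's theorem, $b|_E$ is differentiable almost everywhere. Put $b'=0$ at the other points. For $\xi\in H$ and a control $h$, let $\rho^{\xi,h}$ solve
$$d\rho=\big(L(u)\rho+b(X)h\big)dt+b'(X)[P\rho]\,dW,\qquad\rho(0)=\xi.\tag{7}$$
This equation is well posed by localization, since $u$ is almost surely bounded.

**Lemma 7.** *Suppose that $v_n\to v$ and $v_n'=v_n+\delta_n\xi_n\to v$ in $C_0^1$, that $\delta_n\downarrow0$, and that $\xi_n\to\xi$ in $H$. Let $h$ be a bounded control. Let $u_n$ start at $v_n$ and be driven by $W$, and let $u_n^h$ start at $v_n'$ and be driven by $W^{\delta_nh}$. Then $\rho_n=(u_n^h-u_n)/\delta_n$ satisfies $\rho_n(T)\to\rho^{\xi,h}(T)$ in probability in $H$.*

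*Proof.* By Lemmas 4 and 5, (4) and interpolation, both $u_n$ and $u_n^h$ tend to $u$ uniformly on $[0,T]\times D$, in probability. Also, $\sup_t\|\rho_n\|$ is bounded in probability.

The process $\rho_n$ solves (7) with datum $\xi_n$ and an additional force $f_n\,dt+G_n\,dW$. Since $F'$ and $b$ are continuous, $f_n\to0$ in $L^2(0,T;H)$ in probability. With $X_n=Pu_n$,
$$G_n=\delta_n^{-1}\big(b(X_n+\delta_nP\rho_n)-b(X_n)\big)-b'(X)[P\rho_n],\qquad\|G_n\|_{\mathcal L_2}\le C\|\rho_n\|.$$

In (S), $G_n=0$. In (M), the processes $X_n$ and $X$ have bounded, uniformly elliptic diffusion coefficients. They and their drifts are uniformly bounded until the corresponding solution leaves a ball of $L^\infty$. By Krylov's estimate [18, §2.2], the expected time that such a stopped process spends in a Borel set tends to $0$ with the Lebesgue measure of the set, uniformly in $n$.

The theorems of Lusin and Egorov now give a compact set $\mathcal S\subset E$ with three properties:

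- $b'$ is continuous on $\mathcal S$;
- $b$ is differentiable at the points of $\mathcal S$, with a uniform remainder;
- the expected time that $X_n$ or $X$ spends outside $\mathcal S$ is as small as we wish, uniformly in $n$.

Hence $G_n\to0$ in $dt\otimes\mathbb P$-measure, and so $\int_0^T\|G_n\|_{\mathcal L_2}^2dt\to0$ in probability. Itô's formula for $\|\rho_n-\rho^{\xi,h}\|^2$, stopping and Gronwall's lemma finish the proof. ∎

The main step is the following proposition, proved in Sections 5 and 6.

**Proposition 8.** *Assume the hypotheses of Theorem 1 or Theorem 2. For every $v\in C_0^1$ and $T>0$, there are countably many controls $h^j$ such that, almost surely on $\{u(T)\in\mathcal O\}$, the vectors $\rho^{0,h^j}(T)$ are dense in $H$.*

We may take these controls bounded. Indeed, replace each one by all the versions stopped when $\int\|h\|^2$ reaches an integer. We also include $h^0=0$.

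**Choice of constants.** Let $\mathcal C\subset\mathcal O$ be a closed ball of $C_0^1$ around $u_*$. Take $T$ and $p_0$ from Lemma 6 with $\mathcal U=\mathcal C$. Fix $\theta_0$ such that (6) holds at both times $T$ and $T+1$, and put $C_0=C_{T+1}$. Choose $m\ge2$ so large that
$$\alpha_0:=C_0^{1/m}(1-p_0/2)^{1-1/m}<1.$$
Put $\theta=\theta_0/m$ and $U=e^{\gamma\mathcal H/m}$. For $\Lambda\ge1$ define
$$d_\Lambda(v,v')=1\wedge\Lambda\|v-v'\|^\theta U(v),\qquad[f]_\Lambda=\sup_{v\ne v'}\frac{|f(v)-f(v')|}{d_\Lambda(v,v')}.$$
Below, $u$ and $u'$ are driven by the same noise, and $r=u'-u$.

**Lemma 9.** *Let $\mathcal K\subset C_0^1$ and $\mathcal K'\subset H$ be compact, and let $\kappa>0$. There is $\delta_0\in(0,1)$ with the following property. Suppose $v,v'\in\mathcal K$, $0<\delta<\delta_0$ and $(v'-v)/\delta\in\mathcal K'$, and let $u,u'$ start at $v,v'$. Then, for every $\Lambda\ge1$ and every $f$ with $[f]_\Lambda\le1$,*
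$$|\mathcal P_Tf(v)-\mathcal P_Tf(v')|\le\Lambda\,\mathbb E\big[\|r(T)\|^\theta U(u(T))1_{u(T)\notin\mathcal C}\big]+\kappa\Lambda\delta^\theta.\tag{8}$$

*Proof.* Suppose (8) fails along a sequence $(v_n,v_n',\delta_n,\Lambda_n,f_n)$ with $\delta_n\downarrow0$. Passing to a subsequence, we are in the setting of Lemma 7. We may assume $0\le f_n\le1$. Take the controls $h^j$ associated with the limit $v$, and put
$$Z_n^j=\big(\|u_n^{h^j}(T)-u_n(T)\|/\delta_n\big)^\theta U(u_n(T)),\qquad Z^j=\|\rho^{\xi,h^j}(T)\|^\theta U(u(T)).$$
For each $j$, we have $Z_n^j\to Z^j$ in probability. By (6) the sequence is bounded in $L^m$, so it converges in $L^1$.

Since $\rho^{\xi,h}=\rho^{\xi,0}+\rho^{0,h}$, Proposition 8 gives $\inf_jZ^j=0$ on $\{u(T)\in\mathcal C\}$. By dominated convergence, there is a random index $J$ taking finitely many values such that
$$\mathbb EZ^J<\mathbb E\big[Z^01_{u(T)\notin\mathcal C}\big]+\kappa/2.\tag{9}$$

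The $\sigma$-field of $W|_{[0,T]}$ is generated by the independent standard Gaussians $\ell_l(W)=\int_0^T\langle k_l,dW\rangle$, where $(k_l)$ is an orthonormal basis of $L^2(0,T;H)$. We may therefore change $J$ on a set of small probability, preserving (9), so that $J=J(W)$ is determined by finitely many events of the form $\{\ell_l(W)\le x\}$.

The shift $W\mapsto W^{\delta_nh^j}$ moves each $\ell_l$ by $O(\delta_n)$. Hence
$$\mathbb P\big(J(W^{\delta_nh^j})\ne J(W)\big)=O(\delta_n).$$
Let $S_n$ be the time-$T$ solution map from $v_n'$. The last estimate and (4) give
$$\begin{aligned}\sum_j\mathbb E\big[1_{J(W)=j}\,f_n(u_n^{h^j}(T))\big]&=\sum_j\mathbb E\big[1_{J(W^{\delta_nh^j})=j}\,f_n(S_n(W^{\delta_nh^j}))\big]+O(\delta_n)\\&=\mathcal P_Tf_n(v_n')+O(\delta_n).\end{aligned}$$
It follows that
$$\frac{|\mathcal P_Tf_n(v_n)-\mathcal P_Tf_n(v_n')|}{\Lambda_n\delta_n^\theta}\le\mathbb EZ_n^J+O(\delta_n^{1-\theta})\longrightarrow\mathbb EZ^J.$$

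On the other hand, $\mathcal C$ is closed and $u_n(T)\to u(T)$ in probability in $C_0^1$. By Fatou's lemma, the right side of (8), divided by $\Lambda_n\delta_n^\theta$, has lower limit at least $\mathbb E[Z^01_{u(T)\notin\mathcal C}]+\kappa$. By (9), inequality (8) holds for large $n$, a contradiction. ∎

### Proof of Theorems 1 and 2, given Proposition 8

Let $u,u'$ start at $u_0\ne u_0'$, and put
$$\delta=\|u_0-u_0'\|,\qquad Y=\frac{\|r(T+1)\|^\theta U(u(T+1))}{\delta^\theta U(u_0)}.$$
Let $\gamma'=\gamma(1-e^{-\kappa_0(T+1)})$. By (6) and Hölder's inequality, every event $B$ satisfies
$$\mathbb E[Y1_B]\le\big(C_0e^{-\gamma'\mathcal H(u_0)}\big)^{1/m}\,\mathbb P(B)^{1-1/m}.\tag{10}$$
Choose $R$ so that $\mathbb EY\le1/2$ whenever $\mathcal H(u_0)>R$.

Now suppose $\mathcal H(u_0)\le R$. By Lemma 4, $\sup_{t\le1}\|r\|/\delta$ is bounded in probability. By Lemma 5, so are the suprema of $|u|$ and $|u'|$ on $[1/2,1]\times D$. Duhamel's formula on $[1/2,1]$ and the Lipschitz property of $b$ then bound $r(1)/\delta$ in probability in $H_1$. So there are compact sets $\mathcal K,\mathcal K'$, independent of $u_0$ and $u_0'$, such that
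$$\Omega_1=\{u(1),u'(1)\in\mathcal K,\ r(1)/\delta\in\mathcal K'\}$$
has probability at least $1-p_0/2$. The event $B=\Omega_1^c\cup\{u(T+1)\notin\mathcal C\}$ has probability at most $1-p_0/2$.

Take $\delta_0$ from Lemma 9 with $\kappa=(1-\alpha_0)/2$, and set $\Lambda=\delta_0^{-\theta}$. Suppose that $[f]_\Lambda\le1$ and $d_\Lambda(u_0,u_0')<1$, so that $\delta<\delta_0$. Condition at time $1$. Use (8) on $\Omega_1$ and the definition of $[f]_\Lambda$ on its complement. With (10), this gives
$$|\mathcal P_{T+1}f(u_0)-\mathcal P_{T+1}f(u_0')|\le\Lambda\delta^\theta U(u_0)\big(\mathbb E[Y1_B]+\kappa\big)\le\frac{1+\alpha_0}2\,d_\Lambda(u_0,u_0').\tag{11}$$
The final bound also holds when $\mathcal H(u_0)>R$, since then $\mathbb EY\le1/2$. Markov operators do not increase oscillation, so $[\mathcal P_{T+1}f]_\Lambda\le1$.

Choose a $C_0^1$-ball around $0$ on which $d_\Lambda\le1/2$. By Lemma 6, at some time $t_*=n(T+1)$ every solution lies in this ball with probability at least $p_1>0$. Hence $\operatorname{osc}\mathcal P_{t_*}f\le1-p_1/2$. Use this for pairs with $d_\Lambda=1$. For the other pairs, apply (11) to $\mathcal P_{(n-1)(T+1)}f$. We obtain
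$$[\mathcal P_{t_*}f]_\Lambda\le\max\Big(\frac{1+\alpha_0}2,\,1-\frac{p_1}2\Big)[f]_\Lambda.$$
Since $\operatorname{osc}f\le[f]_\Lambda\le2\|f\|_{\mathrm{Lip}_b(H)}$, iteration proves (2) for $s=0$. It also proves that $\nu$ is unique.

Finally, let $0<s<s'<3$ and $\|f\|_{\mathrm{Lip}_b(H^s)}\le1$. Let $\Pi$ project onto the eigenspaces with $\mu_j\le K^2$, where $K\ge1$. Apply the case $s=0$ to $f\circ\Pi$, and apply Lemma 5 to $f-f\circ\Pi$. The left side of (2) is then at most $C(K^se^{-\alpha t}+K^{s-s'})$. Take $K=e^{\alpha t/s'}$. ∎

## 5. Proposition 8 for modal noise

This section and the next use the following consequence of the Carleman estimate for the Ginzburg–Landau operator, due to Fu [19] and to Rosier and Zhang [20].

**(UC)** *Let $I$ be a bounded open interval, and let $\phi\in L^2_{\rm loc}(I;H_2)\cap H^1_{\rm loc}(I;H)$ satisfy $|\partial_t\phi+\bar a\Delta\phi|\le C|\phi|$. If $\phi=0$ on $I\times G$ for a nonempty open set $G\subset D$, then $\phi=0$ on $I\times D$.*

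We also use the identity
$$F'(e^{i\omega})z=(\sigma+1)z+\sigma e^{2i\omega}\bar z.\tag{12}$$
It shows that, as $\omega$ ranges over any nonempty open interval, the real span of the maps $cF'(e^{i\omega})$ contains every antilinear map of $\mathbb C$.

**Lemma 10.** *Let $Y_t=\int_0^ty\,dW$, where $y$ is progressively measurable and $\int_0^T\|y\|_{\mathcal L_2(H,H)}^2dt<\infty$ almost surely. Then, almost surely, for almost every $t$, each vector in the range of $y_t$ is a cluster point in $H$ of $(Y_{t+\delta}-Y_t)/\sqrt\delta$ as $\delta\downarrow0$.*

*Proof.* By localization, assume $\mathbb E\int\|y\|_{\mathcal L_2}^2<\infty$. For almost every $t$,
$$\delta^{-1}\,\mathbb E\int_t^{t+\delta}\|y_{t'}-y_t\|_{\mathcal L_2}^2dt'\to0.$$
For such a $t$, choose $\delta_n\downarrow0$ so fast that, almost surely,
$$\frac{Y_{t+\delta_n}-Y_t}{\sqrt{\delta_n}}-\frac{y_t(W_{t+\delta_n}-W_{t+\delta_{n+1}})}{\sqrt{\delta_n-\delta_{n+1}}}\to0.$$
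Given the past up to time $t$, the subtracted terms are independent and identically distributed Gaussian vectors. Their support is the closure of the range of $y_t$, so they cluster at every point of that set. Fubini's theorem concludes. ∎

**Step 1: the controls.** Write $L=L(u(t))$. For $e\in E$, define $K_t\in\mathcal L(E)$ and $M_t\in\mathcal L(E,H_2)$ by
$$d(Ke)=b_0'(X)[Ke]\,(dW_0+\vartheta\,dt),\quad K_0=\mathrm{Id},\qquad M_te=\int_0^tb_1'(X)[Ke]\,dW_1.$$
Both processes are continuous. The matrix $K_t$ is invertible, being the fundamental matrix of a linear stochastic equation.

For a deterministic $z\in C^1([0,T];E)$ with $z(0)=0$, solve in $QH$
$$dy=QL(Kz+y)\,dt+(dM)z,\qquad y(0)=0.$$
Then $\rho=Kz+y$ equals $\rho^{0,h}$ for the adapted control
$$h=b_0(X)^{-1}\big(K\dot z+b_0'(X)[Kz]\vartheta-PL\rho\big).$$
Let $z$ range over a countable $\mathbb Q$-vector space that is dense among such paths. These are our controls.

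We need one more almost sure property of $M$.

**(G)** *For each $e$ in a fixed basis of $E$, the path $Me$ is a uniform limit in $H_2$ of paths $\int_0^\cdot b_1'(X)[Ke]\,k\,dt$ with $k\in L^2(0,T;QH)$.*

To prove it, work under $\mathbb P_R$. Define $\tilde K$ and $\tilde M$ as above, using $\tilde X$ and $\tilde W_0$. Then $(\tilde X,\tilde K)$ is independent of $W_1$. Given this pair, $\tilde Me$ is a Wiener integral with a deterministic integrand. Expand $W_1$ in an orthonormal basis of $L^2(0,T;QH)$. By the Itô–Nisio theorem, the resulting series for $\tilde Me$ converges uniformly, almost surely. This gives (G) on $\{\tau_R>T\}$. Now let $R\to\infty$.

**Step 2: reduction to the adjoint equation.** Fix a sample path outside the null sets of Step 1, of Lemma 5, and of Lemma 10 applied to the processes $Me$ and $\int b\,dW$. Assume $u(T)\in\mathcal O$. The rest of the argument is deterministic.

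Let $\psi\in H$ be orthogonal to all the vectors $\rho(T)$ of Step 1. These vectors form a $\mathbb Q$-vector space, so it suffices to show that $\psi=0$.

Solve $-\dot\phi=QL^*\phi$ in $QH$, with $\phi(T)=Q\psi$. The function $\phi$ is continuous in $H$ and Lipschitz in $H_2^*$. Therefore
$$\Xi_te=\int_0^t\langle\phi,LKe\rangle\,dt'+\int_0^t\langle\phi,dM\,e\rangle$$
is well defined and continuous in $t$, the last integral being a Riemann–Stieltjes integral. Pair $\phi$ with the pathwise equation for $y-\int(dM)z$, and integrate by parts. This gives
$$0=\langle\psi,\rho(T)\rangle=\langle\psi,K_Tz(T)\rangle+\int_0^T(d\Xi)\,z.$$
By continuity, the right side vanishes for every $z\in C^1$ with $z(0)=0$. Taking $z$ compactly supported in $(0,T)$ gives $\Xi\equiv0$. Taking general $z$ then gives $P\psi=0$.

Since $\Xi\equiv0$, we have $\langle\phi(t),(M_{t+\delta}-M_t)e\rangle=O(\delta)$. By Lemma 10, $\phi(t)$ is orthogonal to the range of $b_1'(X_t)[K_te]$ for almost every $t$. So the Stieltjes integral of $\phi$ against each approximating path in (G) vanishes. Passing to the uniform limit gives $\int_0^t\langle\phi,dM\,e\rangle=0$.

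It follows that $\langle\phi,LKe\rangle\equiv0$ for every $e$, that is, $PL^*\phi=0$. We have proved
$$-\dot\phi=L^*\phi,\qquad\phi(T)=\psi,\qquad\phi(t)\perp E\ \text{ for all } t.\tag{13}$$
The potential in (13) is bounded. Hence $\phi$ has the regularity required in (UC). It is also locally $3/4$-Hölder on $(0,T)$ with values in $L^q$, for every $q<\infty$.

Choose $I=(t_0,T)$, with $t_0>0$, such that $u(t)\in\mathcal O$ on $\bar I$.

**Step 3: generating test functions.** Let $E_+$ be the set of real $p\in E$ with $\inf p/e_1>0$. We prove by induction on $n$ that $\langle\phi,v\rangle=0$ on $I$ for all
$$v=z\,e_1\,p_1^{2\sigma}\cdots p_n^{2\sigma},\qquad z\in\mathbb C,\quad p_l\in E_+.\tag{14}$$
The case $n=0$ is contained in (13).

Each such $v$ satisfies $|v|\le Ce_1$. Its second derivatives are bounded if $n=0$, and are $O(e_1^{2\sigma n-1})$ otherwise. So $v\in W^{2,q}\cap W_0^{1,q}$ for some $q>1$.

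Assume $\langle\phi,v\rangle=0$ on $I$. Fix $p\in E_+$ and $\omega\in(0,\pi)$, and put
$$w=e^{i\omega}p\in E\cap\mathcal O,\qquad\Phi_t(s)=\langle\phi(t),L(u(t)+sw)v\rangle.$$
Differentiating $\langle\phi,v\rangle=0$ gives $\Phi_t(0)=0$ on $I$. For $s$ in a compact subset of $[0,\infty)$, the values of $(u(t)+sw)/e_1$ lie in a compact subset of the upper half-plane. By the homogeneity of $F'$, the function $\Phi_t$ is real analytic near $[0,\infty)$.

Suppose that $\Phi_t^{(j)}(0)=0$ for all $t\in I$. By Lemma 5, $\mathcal N(u)$ is bounded in $H$ on $I$. So for almost every $t\in I$, Lemma 10 gives $\delta_l\downarrow0$ such that
$$\frac{u(t+\delta_l)-u(t)}{\sqrt{\delta_l}}\to w\quad\text{in } H.$$
Moreover, the multiplier
$$F^{(j+2)}(u)[v,w,\dots,w,\,\cdot\,]=e_1^{2\sigma}F^{(j+2)}(u/e_1)[v/e_1,w/e_1,\dots,w/e_1,\,\cdot\,]$$
is bounded, and it depends continuously in $L^\infty$ on $u\in\mathcal O$. The increments of $\phi$ are $o(\sqrt{\delta_l})$. The mean value formula on the convex set $\mathcal O$ now gives
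$$0=\lim_l\frac{\Phi^{(j)}_{t+\delta_l}(0)-\Phi^{(j)}_t(0)}{\sqrt{\delta_l}}=\Phi_t^{(j+1)}(0).$$
By continuity, this holds for every $t\in I$.

Thus all derivatives of $\Phi_t$ vanish at $0$, and $\Phi_t\equiv0$ on $[0,\infty)$. Divide by $s^{2\sigma}$ and let $s\to\infty$ to get
$$\langle\phi(t),p^{2\sigma}cF'(e^{i\omega})v\rangle=0.$$
By (12), $\langle\phi(t),p^{2\sigma}\bar v\rangle=0$. Since $z$ in (14) is arbitrary, this completes the induction.

**Step 4: conclusion.** The set $E_+$ is open and nonempty in $\operatorname{span}_{\mathbb R}(e_1,\dots,e_N)$. So the functions $p^{2\sigma}$ separate the same points of $\bar D$ as $e_1,\dots,e_N$ do. By (3), every real $f\in C_c(G)$ is constant on the fibres of $(e_1,\dots,e_N)$. By Stone–Weierstrass, $f$ is a uniform limit of polynomials in the functions $p^{2\sigma}$.

Hence $\phi(t)\perp ze_1f$ for all $z\in\mathbb C$, and $\phi=0$ on $I\times G$. By (UC) and continuity at $T$, we get $\psi=0$. ∎

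## 6. Proposition 8 for one Brownian motion

Take a countable dense set of deterministic controls in $L^2(0,T;E)$. By duality, it suffices to prove, almost surely on $\{u(T)\in\mathcal O\}$, that every solution $\phi$ of (13) vanishes. Fix such a sample path, with $\beta$ nowhere differentiable and $2/5$-Hölder.

Choose $I=(t_0,T)$, an open set $D'$ with $\operatorname{supp}g\subset D'\Subset D$, and $y_0>0$, such that $\operatorname{Im}u>y_0$ on $I\times D'$. Put $\tilde u=u-g\beta$, so that $\partial_t\tilde u=\mathcal N(u)$. Since $F$ is smooth on the upper half-plane, interior parabolic regularity gives $\tilde u,\phi\in C^1(I;C^\infty(D'))$.

**Step 1: a Lie algebra orthogonal to $\phi$.** A *field* is a differential expression
$$V(u)(x)=\Psi\big(x,u(x),\nabla u(x),\dots,\nabla^nu(x)\big),$$
where $\Psi$ is complex-valued and smooth for $x\in D'$ and $\operatorname{Im}u(x)>y_0$. A sequence of fields *converges* if the orders are bounded and the functions $\Psi$ converge in $C^\infty_{\rm loc}$. The bracket $[V,Z]=DZ[V]-DV[Z]$ makes the fields a Lie algebra, and it respects this convergence. Smooth functions of $x$ are regarded as constant fields.

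Let $\mathfrak I$ be the smallest real vector space of fields that contains $g$ and is stable under $[g,\cdot]$, under $[\mathcal N,\cdot]$ and under limits. Consider the fields $Z$ with $[Z,\mathfrak I]\subset\mathfrak I$. By Jacobi's identity they form a closed Lie algebra. It contains $g$ and $\mathcal N$, so it contains $\mathfrak I$. Thus $\mathfrak I$ is itself a Lie algebra.

We claim that
$$\langle\phi(t),V(u(t))\rangle=0\qquad\text{for } t\in I,\ V\in\mathfrak I.\tag{15}$$
The fields that vanish for $x\notin\operatorname{supp}g$ and satisfy this identity form a closed vector space containing $g$. Let $V$ belong to it, and put
$$\Phi(t,s)=\langle\phi(t),V(\tilde u(t)+sg)\rangle.$$
Then $\Phi(t,\beta_t)=0$ on $I$. If $\partial_s\Phi(t,\beta_t)\ne0$ at some time, the implicit function theorem makes $\beta$ differentiable there, which is impossible. So $[g,V]$ belongs to the space.

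Repeating this argument gives $\partial_s^2\Phi(t,\beta_t)=0$. Taylor's formula then yields
$$0=\Phi(t+\delta,\beta_{t+\delta})=\delta\,\partial_t\Phi(t,\beta_t)+o(\delta)+O(|\beta_{t+\delta}-\beta_t|^3).$$
Hence $0=\partial_t\Phi(t,\beta_t)=\langle\phi,[\mathcal N,V](u)\rangle$. So $[\mathcal N,V]$ also belongs to the space, which proves (15).

**Step 2: large shifts.** Let $\mathcal E$ be the space of tame constant fields in $\mathfrak I$. For tame $v_1,\dots,v_j$, we claim that
$$V(u)=cF^{(j)}(u)[v_1,\dots,v_j]\in\mathfrak I\quad\Longrightarrow\quad cF^{(j)}(g)[v_1,\dots,v_j]\in\mathcal E.\tag{16}$$
The last function is extended by zero outside $G$. It is tame by homogeneity.

Put $V_s(u)=V(u+sg)$. The function $(y_1^2+y_2^2)^\sigma(y_1+iy_2)$ is holomorphic in $y_1$ for $|\operatorname{Im}y_1|<y_2$. By Cauchy's estimates, the series
$$V_{s+s'}=\sum_n\frac{s'^n}{n!}[g,\cdot]^nV_s$$
converges in the sense of fields whenever $|s'|\max g<y_0$. This radius does not depend on $s$, so $V_s\in\mathfrak I$ for every $s>0$. Now
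$$s^{j-2\sigma-1}V_s(u)=cF^{(j)}(g+u/s)[v_1,\dots,v_j].$$

As $s\to\infty$, this converges with all derivatives to the claimed limit, for $x$ in compact subsets of $G$. For $u$ in a compact subset of the half-plane, $|g+u/s|$ is comparable to $g+1/s$. By homogeneity and tameness, each derivative of the right side in $(x,u)$ is therefore $O((g+1/s)^{2\sigma})$. So the convergence is also uniform near $\partial G$. This proves (16).

For $v_0,\dots,v_j\in\mathcal E$ with $j\ge1$, we have
$$[v_0,[v_1,\dots,[v_j,\mathcal N]\dots]]=-cF^{(j+1)}(u)[v_0,\dots,v_j]\in\mathfrak I.$$
Hence
$$cF^{(j+1)}(g)[v_0,\dots,v_j]\in\mathcal E.\tag{17}$$
This also holds for $j=0$, because $F''(g)[g,v]=2\sigma F'(g)v$.

**Step 3: multipliers.** Taking $j=0$ and $v_0=g$ in (17) gives $cg^{2\sigma+1}\in\mathcal E$. Insert $j$ copies of this function in (17). We find that $\mathcal E$ is stable under the operators
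$$g^{2\sigma(j+1)}B_j,\qquad B_j=cF^{(j+1)}(1)[c,\dots,c,\,\cdot\,]\in\operatorname{End}_{\mathbb R}(\mathbb C),\quad j\ge0.$$
The $B_j$ are the derivatives at $s=0$ of the analytic map $s\mapsto cF'(1+sc)$. Since $\lambda\ne0$, the argument of $1+sc$ covers an interval. By (12), the span of the $B_j$ contains every antilinear map.

Let $\mathfrak A$ be the algebra of matrix polynomials in a variable $y$ generated by the monomials $y^{j+1}B_j$. It contains elements $R_1,R_2$ whose values at $y=1$ are $z\mapsto\bar z$ and $z\mapsto i\bar z$. A traceless $2\times2$ matrix has scalar square, so
$$(R_1R_2-R_2R_1)^2=\pi(y)\,\mathrm{Id}$$
for a real polynomial $\pi$, and $\pi(1)=-4$. The algebra $\mathfrak A$ is graded by degree, so $y^n\mathrm{Id}\in\mathfrak A$ for some $n\ge1$.

Thus $\mathcal E$ is stable under multiplication by the smooth function $g^{2\sigma n}$. Polynomials are dense in $C^\infty$ of a compact interval. Hence $\mathcal E$ is stable under multiplication by $\chi(g)$, for every real $\chi\in C_c^\infty(0,\infty)$.

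Let $\mathcal E_c=\mathcal E\cap C_c^\infty(G)$. It contains all these functions $\chi(g)$, and it is stable under multiplication by every real smooth function of $g$. So it is stable under each $B_j$. The antilinear maps generate $\operatorname{End}_{\mathbb R}(\mathbb C)$, so $\mathcal E_c$ is stable under that whole algebra. Therefore
$$\mathcal E_c=\mathcal A+i\mathcal A,$$
where $\mathcal A$ is the set of its real-valued elements.

**Step 4: $\mathcal A$ is an algebra stable under $\Delta$.** Let $v,w\in\mathcal A$. By (17),
$$cF''(g)[v,w]=2\sigma(2\sigma+1)\,c\,g^{2\sigma-1}vw\in\mathcal E_c.$$
By Step 3, $vw\in\mathcal A$.

Now take $w=\chi(g)$ equal to $1$ near $\operatorname{supp}v$. The fields $[v,\mathcal N]=L(u)v$ and $[w,\mathcal N]=L(u)w$ lie in $\mathfrak I$. So does their bracket,
$$\big[L(u)w,L(u)v\big]=cF''(u)[w,L(u)v]-cF''(u)[v,L(u)w]=cF''(u)[w,a\Delta v].$$
The terms containing $F'(u)$ cancel because $v$ and $w$ are real. By (16),
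$$2\sigma g^{2\sigma-1}\big(cF'(1)[a]\big)\Delta v\in\mathcal E_c.$$
The constant $cF'(1)[a]=c\big((2\sigma+1)\varepsilon+i\big)$ is nonzero. By Step 3, $\Delta v\in\mathcal A$.

**Step 5: conclusion.** Consider the functions $f\in C^\infty(G;\mathbb R)$ such that $\chi(g)f\in\mathcal A$ for every $\chi\in C_c^\infty(0,\infty)$. They include all smooth functions of $g$. If $\tilde\chi=1$ near $\operatorname{supp}\chi$, then
$$\chi(g)f_1f_2=(\chi(g)f_1)(\tilde\chi(g)f_2),\qquad\chi(g)\Delta f=\chi(g)\,\Delta(\tilde\chi(g)f).$$
By Step 4, these functions form an algebra stable under $\Delta$. So they include all of $\mathcal A_g$.

By (15), $\phi(t)\perp z\chi(g)f$ for all $t\in I$, $z\in\mathbb C$ and $f\in\mathcal A_g$. Since $g$ is admissible, Stone–Weierstrass on $\operatorname{supp}\chi(g)$ gives $\phi=0$ on $I\times G$. By (UC) and continuity at $T$, we get $\psi=0$.

This proves Proposition 8, and with it Theorems 1 and 2. ∎

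## References

1. C. Odasso, *Ergodicity for the stochastic Complex Ginzburg–Landau equations*, Ann. Inst. H. Poincaré Probab. Statist. 42 (2006); arXiv:math/0405519.
2. M. Hairer, *Exponential mixing properties of stochastic PDEs through asymptotic coupling*, Probab. Theory Related Fields 124 (2002).
3. C. Odasso, *Exponential mixing for stochastic PDEs: the non-additive case*, Probab. Theory Related Fields 140 (2008).
4. V. Nersesyan, M. Zhao, *Exponential mixing for the white-forced complex Ginzburg–Landau equation in the whole space*, arXiv:2308.04918.
5. M. Hairer, J. Mattingly, *A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs*, Electron. J. Probab. 16 (2011).
6. X. Peng, J. Huang, R. Zhang, *Ergodicity and exponential mixing of the real Ginzburg–Landau equation with a degenerate noise*, arXiv:2003.00250.
7. R. Liu, K. Lu, *Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise*, arXiv:2608.28459.
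8. S. Kuksin, V. Nersesyan, A. Shirikyan, *Exponential mixing for a class of dissipative PDEs with bounded degenerate noise*, Geom. Funct. Anal. 30 (2020).
9. V. Nersesyan, *The complex Ginzburg–Landau equation perturbed by a force localised both in physical and Fourier spaces*, arXiv:2103.06493.
10. Z. Liu, S. Xiang, Z. Zhang, *Exponential mixing for the stochastic Allen–Cahn equation with localized white noise*, arXiv:2605.06009.
11. Z. Liu, S. Xiang, Z. Zhang, *Exponential mixing for the stochastic Navier–Stokes equation with localized noise*, arXiv:2608.28964.
12. Z. Lian, R. Liu, K. Lu, *Unique ergodicity for the projective process of the 2D Navier–Stokes equation with nondegenerate noise*, arXiv:2608.18075.
13. O. Butkovsky, A. Kulik, M. Scheutzow, *Generalized couplings and ergodic rates for SPDEs and other Markov models*, Ann. Appl. Probab. 30 (2020).
14. A. Agrachev, A. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech. 7 (2005).
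15. P. Friz, A. Shekhar, *Doob–Meyer for rough paths*, Bull. Inst. Math. Acad. Sin. 8 (2013).
16. G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*, Cambridge University Press, 1992.
17. R. Bass, *Diffusions and Elliptic Operators*, Springer, 1998.
18. N. V. Krylov, *Controlled Diffusion Processes*, Springer, 1980.
19. X. Fu, *Null controllability for the parabolic equation with a complex principal part*, J. Funct. Anal. 257 (2009); arXiv:0805.3808.
20. L. Rosier, B.-Y. Zhang, *Null controllability of the complex Ginzburg–Landau equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009), 649–673.
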